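\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[round]{natbib}
\usepackage[margin=2cm]{geometry}

\newcommand{\prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\df}{def}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{exmp}{Example}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\begin{document}

\title{Cuckoo hashing thresholds give the optimal rounding guarantees\\ for subadditive valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a fractional allocation, every buyer requests a random bundle of items, and rounding resolves the conflicts between these requests. For subadditive valuations, half of the welfare can be retained when each item is requested at most once in expectation, and no better guarantee is possible. We determine the optimal guarantee for overbooked markets, with any expected demand and any supply per item. It equals $1/\kappa$, where $\kappa\ge2$ is the smallest average number of choices for which the cuckoo hashing threshold accommodates the demand. With one copy of each item, the guarantee at demand two is $0.402\ldots$, and one third of the welfare can be retained exactly up to demand $2.753\ldots$. The guarantee is approached by a bidding rule that does not depend on the valuations, in which the prices that a buyer faces are exchangeable with simulated prices. A matching upper bound holds for all allocations. As an application, the competitive ratio of the prophet inequality for subadditive buyers against an almighty adversary is reduced from $6+\varepsilon$ to less than $4.98$.
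\end{abstract}

\section{Introduction}

Many algorithms for allocating indivisible items start from a fractional allocation, such as a solution of the configuration linear program \citep{DNS2010}. Each buyer requests a random bundle, and the supply constraints hold only in expectation. The requests must then be \emph{rounded} to a feasible allocation, and the quality of the algorithm depends on how much welfare survives this step.

Call the largest expected number of requests for an item the \emph{load}, and denote it by $\lambda$. Suppose for now that there is one copy of each item. If the valuations are fractionally subadditive, that is, maxima of additive functions, then conflicts can be resolved item by item. The optimal guarantee is $(1-e^{-\lambda})/\lambda$ at every load \citep[see][]{FeigeVondrak2010}. Trade-offs of this kind are the subject of the theory of contention resolution \citep{CVZ2014}.

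General subadditive valuations are harder to handle. A buyer may receive each requested item with probability close to one, and still have little use for the resulting set. \citet{Feige2009} nonetheless showed that one half of the welfare can be retained at load one, and that this constant is optimal.

Loads above one arise naturally. The prophet inequality of \citet{CorreaCristi2023} lets the buyers compete with a simulated copy of the market, which doubles the load. One third of the welfare is retained in the doubled market, and this accounts for a factor of three in their competitive ratio of $6+\varepsilon$. Overlapping tentative allocations also occur in algorithms that work from samples \citep{ChawlaDang2026} and in fair division \citep{Feige2025}. Discarding requests at random and applying Feige's theorem gives the guarantee $1/(2\lambda)$ for $\lambda\ge1$. To our knowledge, the optimal guarantee has not been known at any load greater than one.

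In this paper, we determine the optimal guarantee for every load and every supply. The answer is given by the thresholds at which random hypergraphs cease to be orientable, which are also the load thresholds of cuckoo hashing \citep{DGMMPR2010,FP2012,FM2012}. The reason for the connection is as follows. Subadditivity guarantees a buyer a $1/k$ share of the value of a bundle when $k$ equally likely allocations together give them the whole bundle. We view these allocations as the vertices of an edge. For each item, every edge that requests it must be served by one of its vertices, and each vertex has a limited supply. This is the problem of storing keys in a hash table when each key has $k$ possible locations. The case $k=2$ is the guiding graph of \citet{Feige2009}.

Our rounding rule combines this viewpoint with random scores, as used by \citet{CorreaCristi2023}, and with spatial coupling, a technique from coding theory \citep{KRU2011} that \citet{Walzer2021} applied to hashing. For the converse, we show that any better guarantee would yield a hypergraph that can be oriented beyond the threshold. This hypergraph need not resemble a random one, and its edges can be strongly dependent. Two correlation inequalities show that neither feature helps.

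Section \ref{sec:main} introduces the problem and states the main result. Section \ref{sec:scores} describes the rounding rule, and Section \ref{sec:worst} the matching upper bound. The application to prophet inequalities is given in Section \ref{sec:app}, and Section \ref{sec:disc} concludes. All proofs are in Appendix \ref{app:proofs}.

\section{Rounding fractional allocations}\label{sec:main}

\subsection{Valuations and allocations}

Consider buyers $1,\dots,n$ and a finite set $M$ of items, with $B\ge1$ copies of each item. A \emph{valuation} is an increasing function $v:2^M\to[0,\infty)$ with $v(\emptyset)=0$. It is \emph{subadditive} if $v(A\cup A')\le v(A)+v(A')$ for all $A,A'\subseteq M$. An \emph{allocation} consists of sets $A_1,\dots,A_n\subseteq M$ such that no item belongs to more than $B$ of them, and its welfare is $\sum_i v_i(A_i)$.

\begin{defn}
A \emph{fractional allocation with load} $\lambda>0$ consists of independent random sets $S_1,\dots,S_n\subseteq M$, called requests, such that
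\[
\sum_{i=1}^n\prob(j\in S_i)\le\lambda\quad\text{for all }j\in M.
\]
The \emph{optimal rounding guarantee} $c_B(\lambda)$ is the largest $c$ with the following property. For all $n$ and $M$, all subadditive valuations $v_1,\dots,v_n$, and all fractional allocations with load $\lambda$, some allocation has welfare at least $c\sum_i\E v_i(S_i)$.
\end{defn}

Thus $1/c_B(\lambda)$ is the worst-case gap between the configuration linear program with supply $\lambda$ and the best allocation with supply $B$. The theorem of \citet{Feige2009} states that $c_1(1)=1/2$.

\subsection{Orientability thresholds}

Let $N_t$ be a Poisson random variable with mean $t$, and write $Q_b(t)=\prob(N_t\ge b)$. Define
\[
\psi(t)=\E(N_t-B)^+,\qquad h(x)=\sup_{t\ge0}\{tx-\psi(t)\},\quad x\in[0,1].
\]
Since $\psi=tQ_B-BQ_{B+1}$ is convex with derivative $Q_B$, we have
\begin{equation}\label{eq:h}
h(Q_B(t))=tQ_B(t)-\psi(t)=BQ_{B+1}(t).
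\end{equation}
Hence $h$ increases continuously from $0$ to $B$, and $h(x)=o(x)$ as $x\downarrow0$. Moreover, $h(x)\ge x^2/2$, because $\psi(t)\le t^2/2$. For $B=1$,
\begin{equation}\label{eq:h1}
h(x)=x+(1-x)\log(1-x)=\sum_{k\ge2}\frac{x^k}{k(k-1)}.
\end{equation}

\begin{defn}
For $\kappa=k+\theta$, with an integer $k\ge2$ and $\theta\in[0,1)$, let $m_\kappa(x)=(1-\theta)x^k+\theta x^{k+1}$. We set
\[
T_B(\kappa)=\inf_{0<x\le1}\frac{h(x)}{m_\kappa(x)},\qquad
\kappa_B(\lambda)=\inf\{\kappa\ge2:\kappa\,T_B(\kappa)\ge\lambda\}.
\]
\end{defn}

\begin{rem}
A hypergraph is \emph{$B$-orientable} if every edge can be assigned to one of its vertices, with at most $B$ edges per vertex. For integer $k$, the number $T_B(k)$ is the critical number of edges per vertex for this property in a random $k$-uniform hypergraph, so $kT_B(k)$ is the critical average degree; see \citet{CSW2007} and \citet{FR2007} for graphs, and \citet{Lelarge2012} for the general case. Non-integer average edge sizes were considered by \citet{DGMMPR2010}. These results explain the terminology, but our proofs do not use them.
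\end{rem}

It is convenient to work with an equivalent optimization problem. Let $\G$ be the set of polynomials $g(x)=\sum_{k\ge2}g_kx^k$ with non-negative coefficients such that
\[
g'(1)\le\lambda\quad\text{and}\quad g(x)\le h(x)\ \text{ for all }x\in[0,1].
\]
The coefficient $g_k$ plays the role of the number of edges of size $k$ per vertex.

\begin{lemma}\label{lem:G}
We have $\max_{g\in\G}g(1)=\lambda/\kappa_B(\lambda)$.
\end{lemma}

\subsection{Orientability thresholds determine rounding guarantees}

Our main result follows from Theorems \ref{thm:lower} and \ref{thm:upper} below.

\begin{thm}\label{thm:main}
For every supply $B\ge1$ and every load $\lambda>0$,
\[
c_B(\lambda)=\frac{1}{\kappa_B(\lambda)}.
\]
\end{thm}

\begin{exmp}
Let $B=1$ and $1\le\lambda\le3/2$. By \eqref{eq:h1}, every $g\in\G$ has $g_2\le1/2$, and therefore $g(1)\le(g'(1)+g_2)/3\le\lambda/3+1/6$. Equality holds for $g(x)=x^2/2+(\lambda-1)x^3/3$, which belongs to $\G$. Hence
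\[
c_1(\lambda)=\frac13+\frac1{6\lambda},\qquad 1\le\lambda\le\frac32.
\]
In particular, Feige's guarantee fails at every load greater than one.
\end{exmp}

\begin{exmp}\label{ex:two}
Let $B=1$ and $\lambda=2$. The function $h(x)/x^2$ is convex by \eqref{eq:h1}. At $x=0.61$, it has value $0.6524\ldots$, and its tangent has intercept $0.4136\ldots$ and slope $0.3913\ldots$. Thus $0.413x^2+0.391x^3$ belongs to $\G$. Evaluating $h/m_\kappa$ at the same point shows that $2.482\,T_1(2.482)<2$. Together, these facts give
\[
0.402\le c_1(2)<0.403.
\]
\end{exmp}

Table \ref{tab:values} lists further values. As the load grows, the difference between subadditive and fractionally subadditive valuations quickly becomes small. With several copies of each item, the guarantee $1/2$ survives considerable overbooking. It holds exactly up to load $2T_B(2)$, which is approximately $3.588$ for $B=2$ and $5.755$ for $B=3$.

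\begin{table}[h]
\centering
\begin{tabular}{l|ccccc}
Load $\lambda$ & $1$ & $3/2$ & $2$ & $3T_1(3)\approx2.754$ & $4T_1(4)\approx3.907$\\ \hline
Subadditive & $1/2$ & $4/9$ & $0.402$ & $1/3$ & $1/4$\\
Fractionally subadditive & $0.632$ & $0.518$ & $0.432$ & $0.340$ & $0.251$
\end{tabular}
\caption{Optimal rounding guarantees with one copy of each item. Decimal values are rounded.}\label{tab:values}
\end{table}

\section{Rounding with exchangeable prices}\label{sec:scores}

\subsection{Score rules}

Write $\N=\{0,1,\dots\}$. The $B$-th largest element of a list with fewer than $B$ elements is taken to be zero.

\begin{defn}
A \emph{score rule} consists of a random variable $Z$ and random vectors $b_1,\dots,b_n\in\N^M$ that are independent given $Z$, such that $(Z,b_1,\dots,b_n)$ is independent of the requests. The \emph{bid} of buyer $i$ for item $j$ is $\beta_{ij}=b_{ij}$ if $j\in S_i$, and $\beta_{ij}=0$ otherwise. The \emph{price} $p_{ij}$ is the $B$-th largest of the bids $\beta_{\ell j}$, $\ell\ne i$. Buyer $i$ receives
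\[
A_i=\{j\in M:\beta_{ij}>p_{ij}\}\subseteq S_i.
\]
\end{defn}

These sets form an allocation, since among any $B+1$ buyers, the lowest bidder does not bid above their price. Apart from the shared variable $Z$, score rules are of the same form as the random score generators of \citet{CorreaCristi2023}.

\begin{thm}\label{thm:lower}
For every fractional allocation with load $\lambda$ and every $c<1/\kappa_B(\lambda)$, there is a score rule such that
\[
\E\big(v(A_i)\mid S_i\big)\ge c\,v(S_i)
\]
for every buyer $i$ and every subadditive valuation $v$. The rule can be chosen so that buyers with identically distributed requests have identically distributed scores given $Z$.
\end{thm}

The rule therefore requires no knowledge of the valuations, and its guarantee holds separately for each buyer and each request.

\subsection{Construction of the scores}\label{sec:construction}

Fix $\varepsilon\in(0,1)$ and $g\in\G$ with $g\le(1-\varepsilon)h$. Put $\theta_k=kg_k/\lambda$, so that $\sum_k\theta_k\le1$. For positive integers $w$ and $L$, let $Z$ be uniform on $\{1,\dots,L+w-1\}$. We call $Z$ the \emph{position} of the market.

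Suppose we are given, for every buyer $i$ and position $z$, a distribution $\mu_{i,z}$ on $(\N\cup\{\infty\})^M$. This is a prediction of the prices that buyer $i$ faces at position $z$. Given $Z=z$, each buyer $i$ independently does the following.
\begin{enumerate}
\item Draw $s$ uniformly from $\{z-w+1,\dots,z\}$. If $s\notin\{1,\dots,L\}$, set $b_i=0$ and stop.
\item Draw a size $k$ with probability $\theta_k$. With the remaining probability, set $b_i=0$ and stop.
\item Draw $k-1$ independent vectors $p^{(2)},\dots,p^{(k)}$ from the mixture $w^{-1}\sum_{z'=s}^{s+w-1}\mu_{i,z'}$, and set
\[
b_{ij}=1+\min\big\{p^{(2)}_j,\dots,p^{(k)}_j\big\},\qquad j\in M.
\]
\end{enumerate}

We call the family $(\mu_{i,z})$ \emph{consistent} if, for all $i$ and $z$, the resulting price vector $p_i$ has distribution $\mu_{i,z}$ given $Z=z$. Consistent families exist by a fixed point argument. For such a family, the actual price vector is exchangeable with the $k-1$ simulated ones, given $s$ and $k$. Provided that prices are finite, the buyer wins precisely those requested items for which the actual price is smallest among the $k$ prices. Every item has a smallest price, so subadditivity yields a $1/k$ share of the value of the request.

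The difficulty is that bidding above simulated prices may push all prices to infinity. The constraint $g\le h$ is what prevents this.

\begin{lemma}\label{lem:finite}
There is an integer $w$, depending only on $B$, $\lambda$, $g$ and $\varepsilon$, such that for every $L$, every consistent family is supported on $\N^M$.
\end{lemma}

\begin{rem}
The positions implement spatial coupling. Markets near the ends of the range have fewer bidders, and their finite prices spread inwards through the mixtures in the third step. The proof of Lemma \ref{lem:finite} adapts the potential function argument of \citet{YJNP2014} to buyers with different request probabilities.
\end{rem}

\section{Worst-case valuations}\label{sec:worst}

No method of rounding improves on score rules, even if it has access to the valuations and may allocate items that were not requested.

\begin{thm}\label{thm:upper}
For every $B\ge1$ and $\lambda>0$, we have $c_B(\lambda)\le1/\kappa_B(\lambda)$.
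\end{thm}

The proof uses a market with one item for every pattern of overlaps between bundles that the load permits. The valuations are defined by a linear program, whose dual solution is a hypergraph with allocations as vertices. Duality between integrality gaps and oblivious rounding has been studied in general by \citet{FFT2016}.

To analyze this hypergraph, we measure how far it is from being orientable. For a finite multiset $F$ of non-empty subsets of a finite set $V$, define the \emph{deficiency}
\begin{equation}\label{eq:def}
\df(F)=\max_{D\subseteq V}\big(\#\{e\in F:e\subseteq D\}-B|D|\big).
\end{equation}
It is non-negative, and it is zero if $F$ is $B$-orientable. The next lemma shows that the function $h$ limits orientability in every hypergraph, whatever its structure.

\begin{lemma}\label{lem:poisson}
Let $H$ be a finite multiset of non-empty subsets of $V$, and let $F$ contain an independent Poisson number of copies of each $e\in H$, with mean $q$. Then, for all $x\in[0,1]$,
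\[
\E\df(F)\ge q\sum_{e\in H}x^{|e|}-|V|\,h(x).
\]
\end{lemma}

\begin{rem}
The proof compares the expected deficiency with an affine solution of a Hamilton--Jacobi equation, a method used for mean-field models by \citet{Mourrat2021}. Here, the required differential inequality follows from the inequality of \citet{Harris1960}, which states that increasing events of independent random variables are positively correlated. No limit is needed.
\end{rem}

\section{Application to prophet inequalities}\label{sec:app}

Suppose that $v_1,\dots,v_n$ are independent random subadditive valuations with known distributions and finite expectations. The buyers arrive one at a time and reveal their valuations. Each must immediately and irrevocably be given a set of items that are still in stock. An \emph{almighty adversary} chooses the order of arrival after seeing all valuations and all random choices of the algorithm. An algorithm is \emph{$\rho$-competitive} if its expected welfare is at least $1/\rho$ times the expected welfare of an optimal allocation.

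\citet{CorreaCristi2023} obtained the ratio $6+\varepsilon$ in this model for $B=1$. Their mirror argument can be combined with any score rule for the doubled market, which gives the following consequence of Theorem \ref{thm:lower}.

\begin{cor}\label{cor:prophet}
For every $\rho>2\kappa_B(2B)$, there is a $\rho$-competitive algorithm against an almighty adversary. In particular, there is a $4.98$-competitive algorithm for $B=1$.
\end{cor}

\begin{rem}
By Theorem \ref{thm:upper}, this constant cannot be lowered by substituting a better rounding guarantee for load $2B$. We do not claim that it is the optimal competitive ratio. Other arguments may improve on it, particularly when the order of arrival does not depend on the random choices of the algorithm.
\end{rem}

\section{Discussion}\label{sec:disc}

We have determined the optimal rounding guarantee for subadditive valuations at every load and supply. Feige's constant $1/2$ corresponds to edges of size two, and load one is the point at which random graphs stop being $1$-orientable. At higher loads, it is optimal to mix edges of two consecutive sizes. Simple bidding rules come arbitrarily close to the optimum, once the buyers share a random position.

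Several questions remain. The scores are obtained from a fixed point, and we have not analyzed the time needed to sample them. The worst-case markets have a very large number of items, so better guarantees may be available when the number of items is moderate. Finally, the optimal competitive ratio for subadditive buyers who arrive online is not determined by our results.

\appendix

\section{Proofs}\label{app:proofs}

\begin{proof}[Proof of Lemma \ref{lem:G}]
For fixed $x$, the function $\kappa\mapsto m_\kappa(x)$ is convex and non-increasing. Let $g\in\G$ be non-zero, and put $\kappa=g'(1)/g(1)\ge2$. Jensen's inequality gives $g(1)m_\kappa\le g\le h$, so that $g(1)\le\min\{T_B(\kappa),\lambda/\kappa\}$. Conversely, for every $\kappa\ge2$, the product of this minimum with $m_\kappa$ belongs to $\G$. It remains to maximize the minimum over $\kappa$.

The function $1/T_B=\sup_x m_\kappa(x)/h(x)$ is positive, bounded by two, convex, non-increasing and lower semicontinuous. It is therefore continuous on $[2,\infty)$. Write $\kappa^*=\kappa_B(\lambda)$. For $\kappa\ge\kappa^*$, the minimum is at most $\lambda/\kappa^*$, with equality at $\kappa^*$. If $2\le\kappa<\kappa^*$, then $T_B(\kappa)\le T_B(\kappa^*)=\lambda/\kappa^*$, where the equality holds by continuity.
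\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:finite}]
We first choose $w$. There is $t_0\in(0,1]$ such that
\begin{equation}\label{eq:small}
g'(t^B)<t\quad\text{for all }t\in(0,t_0].
\end{equation}
For $B\ge2$, this holds because $g'(x)\le\lambda x$ on $[0,1]$. For $B=1$, it holds because \eqref{eq:h1} and $g\le(1-\varepsilon)h$ imply $2g_2\le1-\varepsilon$. Let $w$ be an integer with
\begin{equation}\label{eq:w}
\lambda/w<\varepsilon BQ_{B+1}(t_0).
\end{equation}

\emph{A recursion for infinite prices.} Fix a consistent family and an item $j$. Put $a_i=\prob(j\in S_i)$ and $G=g/\lambda$, so that $G'(x)=\sum_k\theta_kx^{k-1}\in[0,1]$. For $y\in[0,1]^n$, let $I_1,\dots,I_n$ be independent Bernoulli variables with means $a_iy_i$, and define
\[
f_i(y)=\prob\Big(\sum_{\ell\ne i}I_\ell\ge B\Big),\qquad \Psi(y)=\E\Big(\sum_{\ell}I_\ell-B\Big)^+.
\]
Each $f_i$ is increasing, and $\partial\Psi/\partial y_i=a_if_i$.

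Let $x_{i,z}$ be the probability under $\mu_{i,z}$ that the price of $j$ is infinite, and set $x_{i,z}=0$ for integers $z$ that are not positions. A score is infinite when all of its simulated prices are infinite. A price is infinite when at least $B$ other bids are infinite. Consistency therefore gives, for all $s,z\in\Z$,
\begin{equation}\label{eq:rec}
\bar x_{i,s}=\frac1w\sum_{z'=s}^{s+w-1}x_{i,z'},\quad
y_{i,s}=\one\{1\le s\le L\}\,G'(\bar x_{i,s}),\quad
\bar y_{i,z}=\frac1w\sum_{s'=z-w+1}^{z}y_{i,s'},\quad
x_{i,z}=f_i(\bar y_z).
\end{equation}
Here and below, omitting the index $i$ denotes the vector over all buyers.

Replace the indicator in \eqref{eq:rec} by $\one\{s\ge1\}$, and iterate the resulting map on $x$, starting from $x\equiv1$. The map is monotone and preserves the property of being non-decreasing in $z$. The iterates thus decrease to a solution of the modified recursion that is non-decreasing in $z$ and dominates the original $x$. From now on, $x$ and $y$ denote this solution. It vanishes at non-positive indices, and it has limits $x^*$ and $y^*$ at $+\infty$ that satisfy
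\[
x_i^*=f_i(y^*),\qquad y_i^*=G'(x_i^*).
\]
Put $t=\sum_ia_iy_i^*$. It suffices to show that $t=0$, since then $x^*=0$.

\emph{An inequality for the limit.} Write $\langle u,u'\rangle=\sum_ia_iu_iu_i'$. Every coordinate of $\bar y_z-\bar y_{z-1}$ lies in $[0,1/w]$. As the $f_i$ are increasing,
\[
\Psi(\bar y_z)-\Psi(\bar y_{z-1})\ge\langle x_{z-1},\bar y_z-\bar y_{z-1}\rangle
\ge\langle x_z,\bar y_z-\bar y_{z-1}\rangle-\frac1w\sum_ia_i(x_{i,z}-x_{i,z-1}).
\]
Summing over $z\ge1$, and interchanging sums of non-negative terms, we obtain
\begin{equation}\label{eq:sum}
\Psi(y^*)+\frac\lambda w\ge\sum_{z\ge1}\langle x_z,\bar y_z-\bar y_{z-1}\rangle=\sum_{s\ge1}\langle\bar x_s,y_s-y_{s-1}\rangle.
\end{equation}
Let $G^*(u)=\max_{\xi\in[0,1]}\{\xi u-G(\xi)\}$. For $s\ge1$, the maximum in $G^*(y_{i,s})$ is attained at $\xi=\bar x_{i,s}$, by convexity of $G$. Hence
\[
\bar x_{i,s}(y_{i,s}-y_{i,s-1})\ge G^*(y_{i,s})-G^*(y_{i,s-1}).
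\]
Since $G^*(0)=0$, the right-hand side of \eqref{eq:sum} is at least $\sum_ia_iG^*(y_i^*)$, which is at least $t\xi-g(\xi)$ for every $\xi\in[0,1]$.

A Bernoulli variable is dominated in the convex order by a Poisson variable with the same mean, and this order is preserved under independent sums. Thus $\Psi(y^*)\le\psi(t)$. Taking $\xi=Q_B(t)$ and using \eqref{eq:h}, we find
\[
\frac\lambda w\ge t\xi-\psi(t)-g(\xi)=h(\xi)-g(\xi)\ge\varepsilon BQ_{B+1}(t).
\]
By \eqref{eq:w}, it follows that $t<t_0$.

Finally, a union bound over sets of $B$ buyers gives $x_i^*\le t^B$. Therefore $t=\sum_ia_iG'(x_i^*)\le g'(t^B)$, and \eqref{eq:small} forces $t=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
By Lemma \ref{lem:G}, there are $\varepsilon\in(0,1)$ and $g\in\G$ with $g\le(1-\varepsilon)h$ and $g(1)/\lambda>c$. Take $w$ from Lemma \ref{lem:finite}, and choose $L$ so large that
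\[
\frac{L}{L+w-1}\cdot\frac{g(1)}\lambda\ge c.
\]

Consider the families $(\mu_{i,z})$ for which $\mu_{i,z}=\mu_{\ell,z}$ whenever $S_i$ and $S_\ell$ have the same distribution. They form a convex set, which is compact in the weak topology because $(\N\cup\{\infty\})^M$ is compact. The construction in Section \ref{sec:construction} maps such a family to the family of conditional distributions of $p_i$ given $Z=z$, which lies in the same set. This map is continuous, since it is composed of products, finite mixtures and continuous transformations. By the Schauder--Tychonoff theorem, it has a fixed point. This fixed point is a consistent family. By Lemma \ref{lem:finite}, it defines a score rule with finite scores, and this rule has the required symmetry.

Fix a buyer $i$. Condition on $S_i=S$, and on the draws $s\in\{1,\dots,L\}$ and $k$ of this buyer. Then $Z$ is uniform on $\{s,\dots,s+w-1\}$. Given $Z$, the price vector $p^{(1)}=p_i$ has distribution $\mu_{i,Z}$ and is independent of the buyer's own draws. Hence $p^{(1)},\dots,p^{(k)}$ are independent and identically distributed. The sets
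\[
S^{(r)}=\Big\{j\in S:p_j^{(r)}=\min_{1\le r'\le k}p_j^{(r')}\Big\},\qquad r=1,\dots,k,
\]
are therefore identically distributed, and their union is $S$. Since all prices are finite integers, $A_i=S^{(1)}$. By subadditivity, the conditional expectation of $v(A_i)$ is at least $v(S)/k$.

The event $s\in\{1,\dots,L\}$ has probability $L/(L+w-1)$, and $\sum_k\theta_k/k=g(1)/\lambda$. Averaging over $s$ and $k$ yields the claim.
\end{proof}

The next two proofs use some elementary properties of the deficiency. Regard the copies of an edge as distinct elements. The expression maximized in \eqref{eq:def} is a sum of products of the indicators $\one\{e\in F\}$ and $\one\{u\in D\}$, minus a linear term. It is therefore supermodular in the pair $(F,D)$. Applying this to maximizers for $F$ and $F'$ gives
\begin{equation}\label{eq:super}
\df(F)+\df(F')\le\df(F\cup F')+\df(F\cap F').
\end{equation}
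For fixed $F$, supermodularity also shows that the union of two maximizers is a maximizer, so there is a largest maximizer $D(F)$. Adding an edge $e$ raises the deficiency by one if $e\subseteq D(F)$, and leaves it unchanged otherwise. Taking $e=\{u\}$ and using \eqref{eq:super}, we see that the event $u\in D(F)$ is increasing in $F$.

\begin{proof}[Proof of Lemma \ref{lem:poisson}]
For $\tau\in[0,1]$ and $r\in[0,\infty)^V$, let $F_{\tau,r}$ contain a Poisson number of copies of each $e\in H$, with mean $\tau q$, and an additional Poisson number of copies of each singleton $\{u\}$, with mean $r_u$. All these numbers are independent. Put $\Phi(\tau,r)=\E\df(F_{\tau,r})$. Then
\[
\Phi(\tau,r)\ge\Phi(0,r)=\sum_{u\in V}\psi(r_u)\ge\sum_{u\in V}(r_u-B).
\]
The derivative of a Poisson expectation with respect to its mean is the expected increment from one more copy. Thus $\partial_{r_u}\Phi=\prob(u\in D(F_{\tau,r}))$, and Harris' inequality gives
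\begin{equation}\label{eq:HJ}
\partial_\tau\Phi=q\sum_{e\in H}\prob\big(e\subseteq D(F_{\tau,r})\big)\ge q\sum_{e\in H}\prod_{u\in e}\partial_{r_u}\Phi.
\end{equation}
Derivatives at the boundary are one-sided.

By continuity, we may assume that $x<1$. Let $K<q\sum_{e\in H}x^{|e|}$. The function
\[
(\tau,r)\mapsto\Phi(\tau,r)-x\sum_{u\in V}r_u-K\tau
\]
tends to infinity with $\sum_ur_u$, uniformly in $\tau$, and so attains its minimum. At a minimizer, $\partial_{r_u}\Phi\ge x$ for all $u$. Then $\partial_\tau\Phi>K$ by \eqref{eq:HJ}, which is only possible if $\tau=0$. The minimum therefore equals $|V|\min_{t\ge0}\{\psi(t)-xt\}=-|V|h(x)$. Comparing with the value at $(\tau,r)=(1,0)$ gives $\E\df(F)\ge K-|V|h(x)$. Letting $K$ increase to $q\sum_{e\in H}x^{|e|}$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Fix $\lambda'\in(0,\lambda)$ and an integer $n>\lambda$, and put $q=\lambda'/n$. By the law of large numbers, there is an integer $R\ge1/\lambda$ such that a binomial variable with parameters $nR$ and $q$ exceeds $\lambda R$ with probability at most $n^{-2}$.

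\emph{The market.} A \emph{label} is a pair $(i,r)$ with $1\le i\le n$ and $1\le r\le R$. The items are all sets $J$ of labels with $|J|\le\lambda R$. Let $O_{i,r}$ be the non-empty set of items that contain $(i,r)$. Buyer $i$ requests $O_{i,r}$ for a uniformly random $r$. Item $J$ is then requested $|J|/R\le\lambda$ times in expectation.

An \emph{outcome} $\omega$ consists of indices $r_i(\omega)$ and an allocation $(A_i(\omega))_i$ with $A_i(\omega)\subseteq O_{i,r_i(\omega)}$. A \emph{cover} for the label $(i,r)$ is a set $C$ of outcomes, all with $r_i(\omega)=r$, such that $\bigcup_{\omega\in C}A_i(\omega)=O_{i,r}$. Consider the linear program that minimizes $W$ over weights $u_i(\omega)\ge0$, subject to
\begin{equation}\label{eq:LP}
\sum_iu_i(\omega)\le W\ \text{ for every outcome }\omega,\qquad
\sum_{\omega\in C}u_i(\omega)\ge1\ \text{ for every label $(i,r)$ and each of its covers }C.
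\end{equation}
Fix an optimal solution. Since $u\equiv1$ is feasible, $W\le n$. Define
\[
v_{i,r}(A)=\min\Big\{\sum_{\omega\in C}u_i(\omega):\ r_i(\omega)=r\text{ for all }\omega\in C,\ \ A\cap O_{i,r}\subseteq\bigcup_{\omega\in C}A_i(\omega)\Big\}.
\]
These are subadditive valuations, and so is $v_i=\max_rv_{i,r}$. Every request has value at least one. Given any allocation $(A_i)$, choose $r_i$ with $v_i(A_i)=v_{i,r_i}(A_i)$. These indices and the sets $A_i\cap O_{i,r_i}$ form an outcome $\omega$, and $\sum_iv_i(A_i)\le\sum_iu_i(\omega)\le W$. Consequently,
\begin{equation}\label{eq:cW}
c_B(\lambda)\le W/n.
\end{equation}

\emph{The hypergraph.} By duality in \eqref{eq:LP}, there are rational numbers $\pi_\omega\ge0$ and $\eta_{i,r,C}\ge0$ with
\[
\sum_\omega\pi_\omega=1,\qquad\sum_{i,r,C}\eta_{i,r,C}=W,\qquad\sum_{r}\sum_{C\ni\omega}\eta_{i,r,C}\le\pi_\omega\ \text{ for all }i,\omega.
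\]
Let $d$ be a common denominator. Create $d\pi_\omega$ vertices of type $\omega$. For each cover $C$ for $(i,r)$, create $d\eta_{i,r,C}$ edges with label $(i,r)$, each containing one vertex of every type in $C$. By the last constraint, this can be done so that every vertex lies in at most one edge of each buyer. We obtain a multiset $H$ of $dW\le dn$ edges on $d$ vertices, in which all degrees are at most $n$.

For a set $J$ of labels, let $H_J$ consist of the edges with a label in $J$. If $J$ is an item, then $H_J$ is $B$-orientable. Indeed, an edge with label $(i,r)\in J$ comes from a cover, so it can be assigned to a vertex whose outcome gives $J$ to buyer $i$. The edges assigned to one vertex belong to distinct buyers, all of whom receive $J$ in its outcome. There are at most $B$ such buyers.

Now let $J$ contain each label independently with probability $q$. It is an item with probability at least $1-n^{-2}$, and the deficiency is always at most $dn$. Hence
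\begin{equation}\label{eq:smalldef}
\E\df(H_J)\le d/n.
\end{equation}

\emph{Removing the dependence.} Let $\phi$ be a supermodular function on the subsets of $X=\{e_1,\dots,e_m\}$, and let $X_q$ contain each element independently with probability $q$. The increment of $\phi$ from adding $e_\ell$ to a subset of $\{e_1,\dots,e_{\ell-1}\}$ is largest when this subset is the whole set. Summing over $\ell$ gives
\[
\E\phi(X_q)\le(1-q)\phi(\emptyset)+q\phi(X).
\]
By \eqref{eq:super}, we can apply this to the edges with one label at a time, conditionally on all other edges. It follows that \eqref{eq:smalldef} remains true when the edges of $H$ are retained independently with probability $q$.

Next, let $F$ be as in Lemma \ref{lem:poisson}. Each edge appears in $F$ with probability $1-e^{-q}\le q$, and its expected number of copies beyond the first is at most $q^2/2$. Each such copy raises the deficiency by at most one. Therefore
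\[
\E\df(F)\le\frac dn+\frac{dnq^2}2\le\frac{d(1+\lambda^2)}n.
\]
Define $g^{(n)}(x)=(q/d)\sum_{e\in H}x^{|e|}$. Lemma \ref{lem:poisson}, the bound on the degrees, and \eqref{eq:cW} give
\[
g^{(n)}\le h+\frac{1+\lambda^2}n\ \text{ on }[0,1],\qquad(g^{(n)})'(1)\le qn\le\lambda,\qquad g^{(n)}(1)=qW\ge\lambda'c_B(\lambda).
\]

\emph{Passing to the limit.} Let $n\to\infty$ along a subsequence on which every coefficient of $g^{(n)}$ converges, and denote the limits by $g_k$, $k\ge1$. For any integer $K\ge1$, the polynomial $g(x)=\sum_{k\le K}g_kx^k$ satisfies $g\le h$ and $g'(1)\le\lambda$. Since $h(x)=o(x)$, we have $g_1=0$, and so $g\in\G$. The coefficients of $g^{(n)}$ with index above $K$ sum to at most $\lambda/K$. By Lemma \ref{lem:G},
\[
\lambda'c_B(\lambda)-\frac\lambda K\le g(1)\le\frac{\lambda}{\kappa_B(\lambda)}.
\]
Letting $K\to\infty$ and $\lambda'\uparrow\lambda$ proves the theorem.
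\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:prophet}]
Let $(O_1,\dots,O_n)$ be an optimal allocation for $(v_1,\dots,v_n)$, with ties broken by a fixed rule. For each buyer, draw $S_i$ from the conditional distribution of $O_i$ given $v_i$, using independent randomness. The pairs $(v_i,S_i)$ are independent, the requests have load $B$, and $\sum_i\E v_i(S_i)$ is the expected optimal welfare. Add $n$ simulated buyers whose requests are independent copies of $S_1,\dots,S_n$. The doubled market has load $2B$, and we apply Theorem \ref{thm:lower} to it with $c=2/\rho$. Denote the real bids by $\beta_i$, the simulated bids by $\beta_i'$, and the set that the score rule gives to real buyer $i$ by $A_i$. Given $S_i$, the set $A_i$ is independent of $v_i$. Hence $\E v_i(A_i)\ge(2/\rho)\E v_i(S_i)$.

Before the first arrival, the algorithm draws $Z$ and the simulated bids. It sets a threshold $\tau_j$ equal to the $B$-th largest simulated bid for item $j$. When buyer $i$ arrives, it draws $S_i$ and $b_i$, and gives the buyer every item $j$ that is in stock and satisfies $\beta_{ij}>\tau_j$.

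The analysis is the mirror argument of \citet{CorreaCristi2023}. Fix $i$. Let $\sigma_j$ be the $B$-th largest of the bids $\beta_{\ell j}$, $\ell\ne i$, and define $\sigma_j'$ in the same way from the bids $\beta'_{\ell j}$, $\ell\ne i$. Put
\[
U=\{j:\sigma_j\le\sigma_j'\},\qquad U'=\{j:\sigma_j'\le\sigma_j\}.
\]
If $j\in U$, then $\sigma_j\le\tau_j$, so fewer than $B$ other real buyers bid above the threshold. Item $j$ is then in stock for buyer $i$, whatever the order of arrival. If $j\in A_i$, then $\beta_{ij}>\tau_j$. Buyer $i$ thus receives at least $A_i\cap U$.

Exchanging $\beta_\ell$ and $\beta_\ell'$ for all $\ell\ne i$ preserves the joint distribution of $v_i$ and the bids, by the symmetry in Theorem \ref{thm:lower}. It leaves $A_i$ unchanged and exchanges $U$ with $U'$. Since $U\cup U'=M$, subadditivity gives
\[
\E v_i(A_i\cap U)=\frac12\E\big[v_i(A_i\cap U)+v_i(A_i\cap U')\big]\ge\frac12\E v_i(A_i)\ge\frac1\rho\E v_i(S_i).
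\]
Summing over $i$ proves the first claim. For $B=1$, Example \ref{ex:two} gives $2\kappa_1(2)\le2/0.402<4.98$.
\end{proof}

\end{document}
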